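\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Av}{\mathsf{A}}
\newcommand{\const}{\mathrm{const}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}

\title[Haar approximation of Wigner eigenvectors]{How many eigenvectors of a Wigner matrix are Haar distributed?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The infinitesimal form of Stein's method of exchangeable pairs shows that rank $o(n)$ projections of a Haar orthogonal matrix are nearly Gaussian, but it relies on exact rotation invariance. We adapt the method to the eigenvector matrix of a real Wigner matrix and find the exponent at which this matrix stops being Haar distributed. Suppose that the entries have smooth densities and that the first non-Gaussian moment of the off-diagonal entries has order $p$; for $p\ge5$ we also impose a moment condition on the diagonal. Then any $n^{1-2/p-\delta}$ consecutive eigenvectors, with all their coordinates, are asymptotically Haar distributed in total variation. Away from the center of the spectrum, the law of $n^{1-2/p+\delta}$ consecutive eigenvectors is asymptotically singular to Haar measure. The critical number is thus $n^{1/3}$ for skewed entries, and $n^{1/2}$ for symmetric entries with non-Gaussian kurtosis.
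\end{abstract}
\maketitle

\section{Introduction}

Stein's method of exchangeable pairs \cite{stein86} identifies the approximate law of a random object from its response to a small random change. When a Lie group acts, the change can be made infinitesimal. This idea goes back to Stein \cite{stein95} and was developed by Meckes \cite{meckes}. Chatterjee and Meckes \cite{CM} gave it a multivariate form and used it to compare random orthogonal matrices with Gaussian ones.

In outline, their argument is the following. Multiplying a Haar-distributed matrix $M$ by a small random rotation does not change its law. Hence $\E\mathcal Lf(M)=0$ for every smooth $f$, where $\mathcal L$ is the Laplacian of the group. On functions of a few linear statistics of $M$, the operator $\mathcal L$ is close to a multiple of the Ornstein--Uhlenbeck generator, which characterizes the Gaussian law. This leads to the main application in \cite{CM}.

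\begin{thm}[Chatterjee--Meckes \cite{CM}]\label{cm}
Let $M$ be Haar distributed on the $n\times n$ orthogonal group, $n\ge2$, and let $A_1,\dots,A_k$ be real matrices with $\tr(A_iA_j^T)=n\delta_{ij}$. The Wasserstein distance from $(\tr(A_iM))_{i\le k}$ to a standard Gaussian vector is at most $\sqrt2\,k/(n-1)$.
\end{thm}

The eigenvector matrix of a Wigner matrix is a random orthogonal matrix to which this argument does not apply, unless the entries are Gaussian. It is nevertheless a guiding principle of the subject that it should resemble a Haar matrix; see the survey \cite{OVW}. The question asked in \cite{CM} about Haar and Gaussian matrices therefore has a natural counterpart. How large a part of the eigenvector matrix can be observed before it can be told apart from a Haar matrix?

We show that the answer, for consecutive eigenvectors, is $n^{1-2/p+o(1)}$ columns, where $p$ is the order of the first non-Gaussian moment of the entries $x_{jk}$. The exponent has a simple explanation. Let $P$ be the projection onto $m=\rho n$ eigenvectors at a nonzero energy. A normalized off-diagonal entry of $P$ behaves like a Gaussian variable plus a multiple of $\sqrt\rho\,x_{jk}$. Its $p$th cumulant is of order $\rho^{p/2}$, and this can be detected from $n^2$ entries once $n\rho^{p/2}$ is large. Most of our work goes into showing that no other test does better.

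The paper is organized as follows. Section \ref{abstract} contains an abstract theorem, which bounds the total variation distance to Haar measure by the failure of infinitesimal rotation invariance. Section \ref{wigner} states the main result, Theorem \ref{main}, and deduces a version of Theorem \ref{cm} for Wigner eigenvectors. Section \ref{proofs} contains the proof, which has two further ingredients. The first is a way to change one matrix entry without moving the chosen eigenvectors, so that test functions never have to be differentiated. The second is a way to obtain cancellation from rotations of boundedly many coordinates.

\medskip
\noindent{\bf Other approaches to eigenvectors.}
Knowles and Yin \cite{KY} and Tao and Vu \cite{TV} compared eigenvector entries of two Wigner matrices under moment matching; in \cite{TV}, four matching moments give joint normality of $n^{c}$ entries for a small $c$. Bourgade and Yau \cite{BY} removed the matching by means of the eigenvector moment flow, and Marcinek and Yau \cite{MY} obtained joint normality of any fixed number of projections in the bulk. More recently, Benigni and Lopatto \cite{BL} proved quantitative universality theorems, Bao, Bucht and Schnelli \cite{BBS} studied order statistics of edge eigenvectors, and Osman \cite{Os} proved Gumbel laws for the largest entries. These results concern selected coordinates or particular statistics, whereas Theorem \ref{main} concerns all measurable functions of the chosen eigenvectors and locates the point where Haar behavior ends. On the other hand, we assume smooth densities, so our theorem does not contain theirs.

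\subsection{Notation and conventions}
The total variation distance $d_{TV}$ is the supremum over measurable sets of the difference of the two probabilities. The Euclidean, operator and Hilbert--Schmidt norms are $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_{HS}$. The standard basis is $\e_1,\dots,\e_n$, and $\one=\sum_j\e_j$. An \emph{edge} is a set $e=\{j,k\}$ of indices; it is a \emph{loop} if $j=k$. Entries of symmetric matrices are indexed by edges, and $E_e$ is the symmetric matrix with entry $1$ at $e$ and zeros elsewhere.

For a real symmetric $n\times n$ matrix $X$, let $H=X/\sqrt n$ have eigenvalues $\lambda_1\le\dots\le\lambda_n$ and orthonormal eigenvectors $u_1,\dots,u_n$, taken with independent uniform signs. For a set $I$ of $m$ indices, $\Lambda_I=(\lambda_a)_{a\in I}$, and $U_I$ is the $n\times m$ matrix with columns $u_a$, $a\in I$. Finally, $M_m$ denotes the first $m$ columns of a Haar orthogonal matrix independent of $X$.

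\section{An abstract approximation theorem}\label{abstract}

Let $n\ge3$ and $m<n$. For a function $f$ of an $n\times m$ matrix $U$ with orthonormal columns, put
$$\Omega_{jk}=\e_j\e_k^T-\e_k\e_j^T,\qquad \nabla_{jk}f(U)=\frac{d}{dt}\Big|_{t=0}f(e^{t\Omega_{jk}}U),\qquad \mathcal L=\sum_{j<k}\nabla_{jk}^2.$$
We solve the Stein equation by the semigroup method of Barbour \cite{barbour90}.

\begin{lemma}\label{stein}
If $g$ is smooth and $0\le g\le1$, then $f=-\int_0^\infty\big(e^{t\mathcal L}g-\E g(M_m)\big)dt$ satisfies
$$\mathcal Lf=g-\E g(M_m),\qquad \sum_{j<k}(\nabla_{jk}f)^2\le\frac{\pi^2}{8(n-2)}.$$
\end{lemma}

\begin{proof}
Lift $g$ to $SO(n)$, with the bi-invariant metric for which the $\Omega_{jk}$ are orthonormal. Then $\mathcal L$ is the Laplacian, which gives the equation, and the Ricci curvature is $r=(n-2)/2$. The reverse Poincar\'e inequality \cite[Theorem 4.7.2]{BGL} states that
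$$|\nabla e^{t\mathcal L}g|^2\le\frac{r}{e^{2rt}-1}\Big(e^{t\mathcal L}g^2-(e^{t\mathcal L}g)^2\Big).$$
The last factor is at most $1/4$. Taking square roots and integrating in $t$ gives $|\nabla f|\le\pi/(4\sqrt r)$.
\end{proof}

\begin{thm}\label{abs}
Let $X$ be a random symmetric matrix with a smooth density $e^{-\mathcal V}$. Define the symmetric matrix $\Psi$ by $d\mathcal V=\frac12\tr(\Psi\,dX)$, and suppose that $\E\|\Psi\|\|X\|<\infty$. If $\chi$ is a function of the eigenvalues with values in $[0,1]$, then
$$d_{TV}\big((\Lambda_I,U_I),(\Lambda_I,M_m)\big)\le\E(1-\chi)+\frac{\pi}{4\sqrt{n-2}}\sup_A\big|\E\big[\chi\tr(\Psi[A,X])\big]\big|.$$
The supremum is over smooth compactly supported functions $A(\Lambda_I,U_I)$, invariant under sign changes of the columns, whose values are skew-symmetric matrices with $\|A\|_{HS}\le1$ and $(I_n-U_IU_I^T)A(I_n-U_IU_I^T)=0$.
\end{thm}

\begin{proof}
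Both laws are sign invariant, so it suffices to test smooth, compactly supported, sign-invariant functions $g(\Lambda,U)$ with values in $[0,1]$. Solve the Stein equation for each $\Lambda$. The difference of expectations is $\E\mathcal Lf$, and $|\mathcal Lf|\le1$.

Given all the eigenvalues, the eigenvector matrix has density proportional to $e^{-\mathcal V}$ with respect to Haar measure. Also $\nabla_{jk}\mathcal V=\frac12\tr(\Psi[\Omega_{jk},X])$. Integration by parts on the group gives
$$\E[\chi\mathcal Lf]=\tfrac12\E\big[\chi\tr(\Psi[A,X])\big],\qquad A=\sum_{j<k}(\nabla_{jk}f)\Omega_{jk}.$$
By Lemma \ref{stein}, $\|A\|_{HS}\le\pi/(2\sqrt{n-2})$. Moreover $A$ is orthogonal to every skew-symmetric $\Omega$ with $\Omega U_I=0$, since $e^{t\Omega}$ fixes $U_I$. This is the last condition on $A$.
\end{proof}

\noindent{\em Remark.} For the Gaussian orthogonal ensemble $\Psi=X$, and $\tr(X[A,X])=0$. This is the case of exact symmetry used in \cite{CM}.

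\section{Eigenvectors of Wigner matrices}\label{wigner}

For Haar matrices, Jiang \cite{jiang} showed that $\sqrt n$ is the critical side length for a square submatrix to be Gaussian in total variation. Jiang and Ma \cite{JM} and Stewart \cite{stewart} extended the approximation to $k\times m$ submatrices with $km=o(n)$. The theorem of this section is a threshold of the same kind for the passage from Wigner eigenvectors to Haar measure.

Call a probability density $e^{-V}$ on $\R$ \emph{regular} if $V$ is smooth, each derivative of $V$ has at most polynomial growth, and $\liminf_{|x|\to\infty}\operatorname{sgn}(x)V'(x)>0$. Such a density has exponentially decaying tails. Examples are given by polynomial potentials, the logistic law, and any compactly supported law convolved with a Gaussian.

Let $X=(x_{jk})$ be real symmetric, with independent centered entries on and above the diagonal. The off-diagonal entries have variance $1$ and a regular non-Gaussian density $e^{-V}$. Let $p\ge3$ be the smallest order at which their cumulant $\kappa_p$ is nonzero. The diagonal entries have a regular density $e^{-V_0}$ whose moments of order less than $p/2$ agree with those of $N(0,2)$. For $p\le4$ this only says that they are centered. Neither density depends on $n$.

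\begin{thm}\label{main}
For every $\delta>0$ there is $c>0$ such that the following holds for all large $n$ and every set $I\subseteq\{1,\dots,n\}$ of $m$ consecutive indices.
\begin{enumerate}
\item If $m\le n^{1-2/p-\delta}$, then
$$d_{TV}\big((\Lambda_I,U_I),(\Lambda_I,M_m)\big)\le n^{-c}.$$
\item If $m\ge n^{1-2/p+\delta}$ and $|a-n/2|\ge\delta n$ for some $a\in I$, then
$$d_{TV}(U_I,M_m)\ge1-n^{-c}.$$
\end{enumerate}
\end{thm}

\noindent{\em Remarks.}
\begin{enumerate}
\item Both parts hold at the spectral edges. Part (i) also holds at the center of the spectrum, but there our test loses its leading term and we do not determine the threshold.
\item Some continuity assumption is necessary in part (i): for discrete entries the distance is $1$.
\end{enumerate}

\begin{cor}
Let $I$ be as in part (i) of Theorem \ref{main}.
\begin{enumerate}
\item Let $A_1,\dots,A_k$ be $m\times n$ matrices with $\tr(A_iA_j^T)=n\delta_{ij}$, let $W=(\tr(A_iU_I))_{i\le k}$, and let $W_0$ be standard Gaussian in $\R^k$. If $f$ is $1$-Lipschitz and $|f|\le1$, then
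$$|\E f(W)-\E f(W_0)|\le\frac{\sqrt2\,k}{n-1}+2n^{-c}.$$
\item If $km=o(n)$, the total variation distance between any $k\times m$ submatrix of $\sqrt n\,U_I$ and a matrix of independent standard Gaussians tends to zero.
\end{enumerate}
\end{cor}

\begin{proof}
Combine Theorem \ref{main} with Theorem \ref{cm} and with the result of \cite{JM,stewart} quoted above.
\end{proof}

\subsection*{Example}
Let all the entries be distributed as $\sqrt{1-t}\,\xi+\sqrt t\,g$, where $0<t<1$, $\xi$ is a standardized Bernoulli variable, and $g$ is an independent standard Gaussian. If the coin is biased then $p=3$, and the top $m$ eigenvectors cease to be Haar distributed at $m=n^{1/3+o(1)}$. If it is fair then $p=4$, and the transition is at $m=n^{1/2+o(1)}$.

\section{Proofs}\label{proofs}

We may assume that $\delta<1/(2p)$. Put $\rho=n^{-2/p-\delta}$ for part (i) and $\rho=n^{-2/p+\delta}$ for part (ii), and let
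$$\Delta=n\rho^{p/2}=n^{\mp p\delta/2}.$$
In part (ii) we pass to a subinterval of $I$ that contains the given index and has $m=\lfloor n\rho\rfloor$ elements.

Let $L=n^\epsilon$, where $\epsilon>0$ is sufficiently small in terms of $p$ and $\delta$. \emph{Both $a\lesssim b$ and $a=O(b)$ mean that $|a|\le L^{c_0}b$ for large $n$, with $c_0$ depending only on $p$.} The orders of all derivatives below are bounded in terms of $p$. A factor independent of $n$ is written ``$\const$''. An event is \emph{overwhelming} if its complement has probability smaller than any power of $1/n$.

\subsection{The spectral window}

Write $V_e=V_0$ for loops and $V_e=V$ otherwise. The matrix $\Psi$ of Theorem \ref{abs} has entries $\Psi_{jk}=V'(x_{jk})$ for $j\ne k$ and $\Psi_{jj}=2V_0'(x_{jj})$. They are centered, and $\E[x_e\Psi_e]=1$ off the diagonal.

We will work with functions of a pair $(X,Y)$ of symmetric matrices. In the actual model $Y=\Psi$; let $\mu_e$ be the resulting law of $(x_e,y_e)$. Let $\Sigma$ be its covariance matrix off the diagonal. Put $\mu_e^*=N(0,\Sigma)$ off the diagonal and $\mu_e^*=N(0,2\Sigma)$ on it. A \emph{hybrid} is obtained from the actual model by changing $\mu_e$ to $\mu_e^*$ at any number of off-diagonal edges, and then giving boundedly many pairs $(x_e,y_e)$ deterministic values of size at most $L$. Put
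$$G=G(z)=(H-z)^{-1},\qquad K=Y/\sqrt n.$$

Let $\varrho$ be the semicircle density on $[-2,2]$, let $\gamma_a$ be its $a/n$-quantile, and let $\m(z)=\int\varrho(x)(x-z)^{-1}dx$, so that $\m^2+z\m+1=0$. We use the local semicircle law and rigidity \cite[Theorems 2.1 and 2.2]{EYY}; see also \cite{EKYY}. For each $\epsilon'>0$, with overwhelming probability,
\begin{gather}
|G_{jk}-\delta_{jk}\m|\le n^{\epsilon'}\Big(\sqrt{\frac{\Im\m}{n\Im z}}+\frac1{n\Im z}\Big)\qquad(|\Re z|\le3,\ n^{\epsilon'-1}\le\Im z\le1),\label{ll}\\
\sup_x\Big|\#\{a:\lambda_a\le x\}-n\int_{-\infty}^x\varrho\Big|\le n^{\epsilon'},\qquad|\lambda_a-\gamma_a|\le\frac{n^{\epsilon'-2/3}}{\min(a,n+1-a)^{1/3}}.\label{rig}
\end{gather}
(The normalization in \cite{EYY} rescales $H$ by $(n/(n-1+\E x_{11}^2))^{1/2}$, which does not affect these bounds.) We take $\epsilon'=\epsilon/4$. The deterministic entries of a hybrid change the counting function by a bounded amount and, by the resolvent expansion, the entries of $G$ by at most $\const\cdot Ln^{-1/2}$. In particular, in every hybrid it is an overwhelming event that each interval of length $1/n$ contains at most $L$ eigenvalues. So is the event that $\|H\|$, $\|K\|$ and all entries of $X,Y$ are $O(1)$, by the usual moment bounds.

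Let $\gamma=\gamma_a$ for a middle index $a$ of $I$, and define $\eta_*,\omega>0$ by
$$\omega=\sqrt{2-|\gamma|+\eta_*},\qquad\eta_*\omega=\rho.$$
For fixed $t>0$, the semicircle mass of $[\gamma-t\eta_*,\gamma+t\eta_*]$ is comparable to $\rho$, and it is at most $\const\cdot t\rho$ if $t\le1$. We will use a window
$$J=[E_-,E_+],\qquad t\eta_*\le\pm(E_\pm-\gamma)\le2t\eta_*,\qquad\bar\rho=\int_J\varrho.$$
For part (i) take $t$ to be a large constant. Then \eqref{rig} shows that $\lambda_a\in J$ for all $a\in I$, with overwhelming probability. For part (ii) take $t$ so small that $\bar\rho\le\rho/4$. Then, with overwhelming probability, $\{a:\lambda_a\in J\}$ is one of at most $L^2$ deterministic subintervals of $I$.

As in \cite{TV}, small denominators are removed by a smooth cutoff. Fix a smooth function $\theta$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty]$. Set
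$$\ell=n^{-1}L^{-3},\qquad\Upsilon=\ell^2\big(\tr G(E_-)^2+\tr G(E_+)^2\big),\qquad\chi=\theta(\Upsilon).$$
If $E_\pm$ are chosen uniformly in their ranges, then with probability at least $1-\const/L$ both are at distance at least $n^{-1}L^{-2}$ from the spectrum, and $\Upsilon\le\const/L$. We may therefore fix deterministic $E_\pm$ such that, in the actual model,
\begin{equation}\label{chi}
\E(1-\chi)\le\const/L.
\end{equation}

\emph{From now on, pointwise estimates are asserted on the intersection of $\{\Upsilon\le2\}$ with an overwhelming event.} The integrands to be estimated vanish outside $\{\Upsilon\le2\}$ and are polynomially bounded in $n$ and the entries, so the exceptional event can be discarded from expectations. We write $O_2(b)$ for a random variable whose $L^2$ norm, with that event discarded, is $O(b)$.

\subsection{Derivative estimates}

The results of this subsection hold uniformly over hybrids. Let $\Gamma'$ be the boundary of the rectangle $J\times[-\eta_*,\eta_*]$, and $\Gamma$ that of $[E_--\ell/4,E_++\ell/4]\times[-2\eta_*,2\eta_*]$. When $\Upsilon\le2$ they enclose the same eigenvalues and stay at distance at least $\ell/4$ from the spectrum. For $z$ on these contours put
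$$\eta=|\Im z|+\frac1n,\qquad\psi=\sqrt{\frac\omega{n\eta}}+\frac1{n\eta}.$$
Then $|\Im\m|\lesssim\omega$, $\|G\|\lesssim1/\eta$, $\frac1n\sum_a|\lambda_a-z|^{-1}\lesssim1$, and
\begin{equation}\label{psi}
n^{-1/2}\lesssim\psi\lesssim1,\quad n\psi^2\lesssim\frac1\eta,\quad\oint\frac{|dz|}\eta\lesssim1,\quad\oint\psi\,|dz|\lesssim\sqrt{\frac\rho n},\quad\oint\m^s\,dz\lesssim\rho.
\end{equation}
The last bound, for a fixed integer $s\ge1$, follows by collapsing the contour onto the real axis, where $|\Im\m^s|\lesssim\omega$.

\begin{lemma}\label{res}
Let $z,z'$ lie on the contours, with primes denoting evaluation at $z'$. Then $|G\e_j|\lesssim\sqrt n\,\psi$, and
\begin{gather*}
G_{jk}=\delta_{jk}\m+O(\psi),\qquad(GK)_{jk}=-\delta_{jk}\m^2+O(\psi),\qquad(GKG')_{jk}\lesssim n\psi\psi',\\
(GKG')_{jk}=\frac{\delta_{jk}}n\tr(GKG')+O\Big(\frac\psi{\eta'}+\frac{\psi'}\eta\Big).
\end{gather*}
\end{lemma}

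\begin{proof}
Suppose first that $|\Im z|,|\Im z'|\ge L/n$. By a net argument we may fix $z$ and $z'$. The estimate for $G_{jk}$ is \eqref{ll}, which also shows that $|G_{kk}|$ is bounded below. The identity $|G\e_j|^2=\Im G_{jj}/\Im z$ gives the column bound, and hence the bound $n\psi\psi'$.

Fix $k$. Let $h$ and $g$ be the $k$th columns of $H$ and $K$ with the $k$th entry set to zero. Let $G^\circ$ be the resolvent of the minor without row and column $k$, padded with zeros. Schur's formula reads
$$G=G^\circ+G_{kk}vv^T,\qquad v=\e_k-G^\circ h=G\e_k/G_{kk}.$$
Thus $v_j\lesssim\psi$ for $j\ne k$, $|G^\circ\e_j|\lesssim\sqrt n\,\psi$, and $\frac1n\tr G^\circ=\m+O(\psi)$. If $F$ is independent of $(h,g)$ and vanishes in row and column $k$, the standard moment bounds for linear and quadratic forms give
$$(Fg)_j\lesssim n^{-1/2}|F^T\e_j|,\qquad h^TFg=\tfrac1n\tr F+O(\|F\|_{HS}/n),$$
and the same with $h$ in place of $g$. The estimate for $GK$ now follows from
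$$(GK)_{kk}=G_{kk}(K_{kk}-h^TG^\circ g),\qquad GK\e_k=G^\circ g+(GK)_{kk}v.$$
For $j\ne k$,
$$(GKG')_{jk}=G'_{kk}\big(G^\circ g-G^\circ KG'^\circ h\big)_j+v_j(GKG')_{kk}\lesssim\frac\psi{\eta'}+n\psi^2\psi',$$
which suffices by \eqref{psi}. On the diagonal, $(GKG')_{kk}=G_{kk}G'_{kk}\,v^TKv'$, and
$$v^TKv'=-\m-\m'+\tfrac1n\tr(G^\circ KG'^\circ)+O(\psi/\eta'+\psi'/\eta).$$
Removing the circles is a perturbation of bounded rank and costs $O(1/(n\eta\eta'))$. Replacing $G_{kk}G'_{kk}$ by $\m\m'$ costs $O((\psi+\psi')n\psi\psi')$. So all the diagonal entries agree up to the stated error.

If $|\Im z|<L/n$, then $1\lesssim\psi$. Put $z_1=\Re z+iL/n$ and use $G(z)=G(z_1)+(z-z_1)G(z)G(z_1)$. Since the columns of $G(z_1)$ and $G(z_1)K$ have norm $O(\sqrt n)$, this gives first $|G\e_j|\lesssim\sqrt n$ and then $G_{jk},(GK)_{jk}\lesssim1$. The last estimate of the lemma follows from $n\psi\psi'\lesssim\psi'/\eta$. Small $\Im z'$ is handled in the same way.
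\end{proof}

Let $P$ be the spectral projection of $H$ for $J$, and let $Q=I_n-P$. Define
\begin{gather*}
R(w)=QG(w),\qquad\Av[f]=\frac1n\sum_{\lambda_a\in J}f(\lambda_a),\qquad S=\Av[R],\\
Z=(1-\bar\rho)^2K-QKQ+2S,\qquad\hat P=\sqrt{n/\rho}\;P,\qquad\hat Z=\sqrt{n/\rho}\;Z.
\end{gather*}
Here $R$ is extended analytically to the inside of $\Gamma$. For $w$ on or inside $\Gamma'$ and $f$ analytic there,
\begin{equation}\label{cauchy}
\begin{gathered}
P=-\frac1{2\pi i}\oint_{\Gamma'}G\,dz,\qquad R(w)^s=\frac1{2\pi i}\oint_\Gamma\frac{G(z)\,dz}{(z-w)^s},\\
\Av[f]=-\frac1{2\pi i}\oint_{\Gamma'}f(z)\,\frac{\tr G(z)}n\,dz.
\end{gathered}
\end{equation}

Let $\partial^\alpha$ denote a list of $|\alpha|$ partial derivatives in the variables $x_e,y_e$. Say that $\alpha$ is a \emph{walk from $j$ to $k$} if its edges, with multiplicity, can be ordered to form such a walk. The empty list is one exactly when $j=k$. Call a function $f$ \emph{flat} if $\partial^\alpha f\lesssim n^{-|\alpha|/2}$ for all $\alpha$, including the empty list.

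\begin{lemma}\label{der}
\begin{enumerate}
\item The cutoff $\chi$ and the entries of $n^{1-s}R(w)^s$ are flat. So is $\rho^{-1}\Av[f]$ when $f$ is a product of entries of $R$. There is a deterministic analytic function $r_0\lesssim1$ such that $\Av[R_{jj}R_{kk}+R_{jk}^2]=\Av[r_0^2]+O(\sqrt{\rho/n})$ for $j\ne k$.
\item For $F=\hat P$ and $F=\hat Z$,
$$\partial^\alpha F_{jk}\lesssim\begin{cases}n^{-|\alpha|/2}\sqrt{n\rho}&\text{if $\alpha$ is a walk from $j$ to $k$},\\ n^{-|\alpha|/2}&\text{otherwise}.\end{cases}$$
\item $P_{jj}=\bar\rho+O(\sqrt{\rho/n})$ and $\hat Z_{jj}\lesssim1$. For $j\ne k$, with $b=\rho^{-1}\int_Jx\varrho(x)\,dx$,
$$\frac{\partial\hat P_{jk}}{\partial x_{jk}}=b\sqrt\rho+O(n^{-1/2}),\qquad\frac{\partial\hat Z_{jk}}{\partial y_{jk}}\lesssim n^{-1/2}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
We use $\partial G/\partial x_e=-n^{-1/2}GE_eG$ throughout.

(i) Lemma \ref{res} gives $(G^s)_{jk}\lesssim n^{s-1}$. Hence $\Upsilon$, $\chi$ and the entries of $G$ are flat, and the claim about $R^s$ follows from \eqref{cauchy}. For $|\alpha|\ge1$ we have $\partial^\alpha\frac1n\tr G\lesssim n^{-|\alpha|/2}\psi^2$, and $\oint\psi^2|dz|\lesssim1/n$. So for uniformly flat $f$,
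\begin{equation}\label{av}
\partial^\alpha\Av[f]=\Av[\partial^\alpha f]+O(n^{-1-|\alpha|/2}).
\end{equation}
As $\Av[1]\lesssim\rho$, this proves the second claim. For the third, put $r_0(w)=\frac1{2\pi i}\oint_\Gamma\m(z)(z-w)^{-1}dz$ and note that
\begin{equation}\label{rr}
\Av\big[|R_{jk}-\delta_{jk}r_0|\big]\lesssim\oint_\Gamma\psi\,\Av\big[|z-\cdot\,|^{-1}\big]\,|dz|\lesssim\sqrt{\rho/n}.
\end{equation}

(ii) We have $Z=KP+PK-PKP+2S-(2\bar\rho-\bar\rho^2)K$, and the last term is harmless. Apart from the factor $n^{-|\alpha|/2}$, we need the bound $\rho$ in general and $\sqrt{\rho/n}$ for non-walks.

Consider $x$-derivatives. A derivative of $G_{jk}$ or $(GK)_{jk}$ is a sum of products of entries of $G$ and $GK$. Each product is $O(\psi)$ if it has an off-diagonal factor, and $\pm\m^s+O(\psi)$ otherwise. The second case occurs only if $\alpha$ is a walk from $j$ to $k$. By \eqref{psi} this settles $P$, $PK$ and $KP$. For $S$, use \eqref{av} and estimate as in \eqref{rr}.

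For $PKP$ we have a double contour integral, and each product contains one entry of $GKG'$. The product is always $O(n\psi\psi')$. If it has an off-diagonal factor it is $O(\psi/\eta'+\psi'/\eta)$. These integrate to $O(\rho)$ and $O(\sqrt{\rho/n})$. Finally, a $y$-derivative replaces $K$ by $n^{-1/2}E_e$, which reduces the claim to the one for $P$.

(iii) The estimate for $P_{jj}$ follows from \eqref{cauchy}. By Lemma \ref{res} and \eqref{rr}, $Z_{jj}=\frac1n\tr(PK+2S)+O(\sqrt{\rho/n})$. Computing residues,
$$\frac1n\tr(PK+2S)=-\frac1{2\pi i}\oint\Big[\frac1n\tr(GK)+\Big(\frac1n\tr G\Big)^2\Big]dz.$$
The terms $\mp\m^2$ cancel, so the integrand is $O(\psi)$ and $\hat Z_{jj}\lesssim1$. The last two claims follow from
\begin{align*}
\sqrt n\,\frac{\partial P_{jk}}{\partial x_{jk}}&=\frac1{2\pi i}\oint_{\Gamma'}(G_{jj}G_{kk}+G_{jk}^2)\,dz=\int_Jx\varrho(x)\,dx+O(\sqrt{\rho/n}),\\
\sqrt n\,\frac{\partial Z_{jk}}{\partial y_{jk}}&=(1-\bar\rho)^2-Q_{jj}Q_{kk}-Q_{jk}^2.\qedhere
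\end{align*}
\end{proof}

\subsection{Cancellation from local symmetries}\label{sym}

A \emph{block} is an ordered set of boundedly many indices. Say that $f(X,Y)$ is \emph{odd at} a block $B$ if it changes sign when $X$ and $Y$ are conjugated by some fixed orthogonal matrix $O_B$ acting only on the coordinates in $B$. Note that $\chi$ is invariant under conjugation and that $P$ and $Z$ are equivariant. For $B=(k_1,\dots,k_s)$ put
$$\zeta_B=\sum_{t=1}^se^{2\pi it/s}\e_{k_t}.$$
If $s\ne2$, there is an $O_B$ with $O_B^T\zeta_B=e^{\pi i/s}\zeta_B$. For $s=1$ it is a reflection. For $s\ge3$ it is a rotation in the plane spanned by $\Re\zeta_B$ and $\Im\zeta_B$, which are orthogonal and of equal length.

We combine such symmetries with Lindeberg's replacement method, which was brought to random matrices in \cite{chatterjee}. Suppose that $f$ is odd at each of several disjoint blocks. Change $\mu_e$ to $\mu_e^*$, one edge at a time, at all edges meeting the first block. The final measure is invariant under $O_B$, so $f$ integrates to zero against it. Hence $\E f$ is a telescoping sum of integrals, in each of which one \emph{marked} edge carries the signed measure $\mu_e-\mu_e^*$. In each term, repeat the procedure with the first block that meets no marked edge, skipping edges that are already Gaussian. We end with a sum in which the marked edges of each term meet all the blocks, and each marked edge meets a block that no earlier one meets. Each sequence of marked edges occurs at most once.

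By Taylor's formula with integral remainder, integration against $\mu_e-\mu_e^*$ can be bounded in any of the following ways:
\begin{itemize}
\item by using no derivative;
\item by second derivatives at $e$, if $e$ is a loop;
\item by third derivatives at $e$, if $e$ is not a loop;
\item by a $p$th derivative in $x_e$ plus a first derivative in $y_e$, if $e$ is not a loop.
\end{itemize}
For the last, first set $y_e=0$ and then use the $p-1$ matching moments of $x_e$. Up to negligible tails, all these derivatives are evaluated at hybrids. In particular,
\begin{equation}\label{oneblock}
\E f\lesssim n\cdot n^{-3/2}+n^{-1}\lesssim n^{-1/2}\qquad\text{if $f$ is flat and odd at some block.}
\end{equation}

Now fix two indices $j\ne l$, called \emph{roots}. A \emph{root edge} joins a root to a non-root. A list $\alpha$ is \emph{admissible} if it has no edge contained in $\{j,l\}$ and none of its root edges meets one of its other edges. Call $f$ \emph{tame} if, for admissible $\alpha$,
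$$\partial^\alpha f\lesssim n^{-|\alpha|/2}(n\rho)^{r/2},$$
where $r$ is the number of $x$-derivatives at root edges. Flat functions are tame, and so are sums and products of tame functions.

The entries of $\hat P$ and $\hat Z$ at root edges are also tame. Indeed, an admissible walk starting at a root consists of root edges. If it contains an $x$-derivative, Lemma \ref{der}(ii) applies. If it does not, we use Lemma \ref{der}(iii), since $Z$ is affine in $Y$ and $P$ does not depend on $Y$.

\begin{lemma}\label{avg}
Suppose that $\Delta\le1$. Let $B$ range over the blocks of a fixed size that avoid the roots. Let the functions $f_B$ be uniformly tame, and suppose that $f_B$ changes sign under $O_B$ and is invariant under $O_{B'}$ for $B'$ disjoint from $B$. Then the average of the $f_B$ is $O_2(n^{-1/2})$.
\end{lemma}

\begin{proof}
A fraction $O(1/n)$ of the pairs of blocks intersect. It therefore suffices to show that $\E f_B\overline{f_{B'}}\lesssim1/n$ for disjoint $B,B'$. This product is tame and odd at both blocks. Expand it as above; there are at most two marked edges. Each is a root edge, an \emph{inner} edge contained in $B\cup B'$, or one of $O(n)$ remaining \emph{outer} edges.

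Suppose an inner edge is marked. It gains a factor $n^{-1}$ or better. A marked outer edge gains a further $n^{-3/2}$, while at a marked root edge we use no derivative. Such terms total $O(1/n)$.

Otherwise one marked edge meets only $B$ and the other only $B'$, so all lists of derivatives are admissible. For each block, the outer edges contribute $n\cdot n^{-3/2}$, and the root edges contribute $\rho^{p/2}+n^{-1/2}\le2n^{-1/2}$. The product is $O(1/n)$.
\end{proof}

Let $c_s$ be the $s$th standard Gaussian moment, and let $\hat Z^{\circ s}$ be the entrywise power of $\hat Z$. Put
$$\sigma=\sqrt\rho+(n\rho)^{-1/2}\ge n^{-1/4},\qquad\bar v=\frac{\|Z\|_{HS}^2}{n\rho}\lesssim1.$$

\begin{lemma}\label{wick}
If $\Delta\le1$, then for each fixed $s\ge0$,
\begin{align*}
\chi\big\|\big(\hat Z^{\circ s}-c_{s+1}\bar v^{(s-1)/2}\hat Z\big)P\big\|_{HS}&=O_2(n\sigma),\\
\chi\big|\hat Z^{\circ s}\one-nc_s\bar v^{s/2}\one\big|&=O_2(n^{3/2}\sigma).
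\end{align*}
Terms containing an odd Gaussian moment are understood to be zero.
\end{lemma}

\begin{proof}
Put $F=Z^2/\rho$, so that $\bar v=\frac1n\tr F$. Its entries are flat by Lemma \ref{der}(ii). For $j\ne k$, the function $\chi^2[(F_{jj}-F_{kk})^2-4F_{jk}^2]$ changes sign under rotation by $\pi/4$ in the $(j,k)$-plane. By \eqref{oneblock} its expectation is $O(n^{-1/2})$. Also $\|Z\|\lesssim1$, so $n^{-2}\|F\|_{HS}^2\lesssim1/(n\rho)$. Averaging over $j$ and $k$ gives
\begin{equation}\label{var}
\E\Big[\frac{\chi^2}n\sum_j(F_{jj}-\bar v)^2\Big]\lesssim\sigma^2.
\end{equation}

Fix roots $j\ne l$, and regard $(\hat Z_{jk},\hat P_{lk})$ as a random vector by choosing the non-root $k$ uniformly. By Good's formula \cite{good}, a joint cumulant of order $r$ of its coordinates is the average of
$$\frac1r\prod_{i=1}^r(\zeta_B^Tv_i),\qquad v_i\in\{\hat Z\e_j,\hat P\e_l\},$$
over all $r$-tuples $B$ of non-roots. (Expand this moment in cumulants and use $\sum_te^{2\pi itr'/r}=0$ for $0<r'<r$.) Tuples with repetitions contribute $O(1/n)$. By Lemma \ref{avg}, every cumulant of order $r\ne2$ is $O_2(n^{-1/2})$ after multiplication by $\chi$. Expressing moments through cumulants, and restoring the terms $k=j,l$, we obtain
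\begin{align*}
\chi(\hat Z^{\circ s}P)_{jl}&=\chi\,c_{s+1}F_{jj}^{(s-1)/2}(\hat ZP)_{jl}+O_2(\sqrt\rho),\\
\chi(\hat Z^{\circ s}\one)_j&=\chi\,nc_sF_{jj}^{s/2}+O_2(\sqrt n).
\end{align*}
The diagonal entries of $\hat Z^{\circ s}P$ and $\hat ZP$ are $O(\sqrt{n\rho})$, so they contribute $O(n\sqrt\rho)$ to the Hilbert--Schmidt norm. The rows of $\hat ZP$ have norm $O(\sqrt n)$. Thus \eqref{var} allows us to replace $F_{jj}$ by $\bar v$.
\end{proof}

\subsection{Moving an entry without moving the eigenvectors}

From here on $Y=\Psi(X)$, except when we refer to flatness or tameness. Fix an edge $e$. Where $\max_jP_{jj}\le1/2$, define
$$N=\nu\,QE_eQ,\qquad\nu=1/(QE_eQ)_e=1+O(\rho),$$
so that $N_e=1$. Let $D$ be differentiation along the vector field $N$. Since $NP=0$, the eigenvalues in $J$ and their eigenvectors do not change along $X+tN$ for small $t$. Hence
$$DP=0,\qquad DN=0,\qquad DR=-n^{-1/2}RNR.$$
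Put
$$\xi=\sqrt n\,\tr(SN)-\sum_{e'\ne e}V_{e'}'(x_{e'})N_{e'},\qquad\D f=Df+\xi f,\qquad\Phi^{(r)}_e=\D^r\chi.$$
The next identity is an integration by parts in the spirit of the Malliavin calculus.

\begin{lemma}\label{transfer}
Let $f(X)$ be smooth, with derivatives of polynomial growth, and supported in $\{\Upsilon\le2,\ \max_jP_{jj}\le1/2\}$. Then
$$\frac{d^r}{dt^r}\E[f\mid x_e=t]=\E[\D^rf\mid x_e=t].$$
\end{lemma}

\begin{proof}
It suffices to take $r=1$. Write $\partial f/\partial x_e=Df-\sum_{e'\ne e}N_{e'}\,\partial f/\partial x_{e'}$ and integrate by parts in each $x_{e'}$. Since $N_e$ is constant, it remains to check that $\operatorname{div}N=\sqrt n\,\tr(SN)$.

As $D\nu=0$, we have $\operatorname{div}N=\nu\operatorname{div}(QE_eQ)$. Compute this divergence in the basis $W_{ab}=u_au_b^T+u_bu_a^T$. The derivative of $Q$ along $W_{ab}$ vanishes unless exactly one of the two eigenvalues, say $\lambda_a$, lies in $J$. In that case it equals $W_{ab}/(\sqrt n(\lambda_b-\lambda_a))$. The coefficient of $W_{ab}$ in the derivative of $QE_eQ$ is then $u_b^TE_eu_b/(\sqrt n(\lambda_b-\lambda_a))$. The sum over $a$ and $b$ is $\sqrt n\,\tr(SE_e)$.
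\end{proof}

Let $\iota=\E V''(x_{12})$, and put
$$\Theta_{jk}=\iota(P_{jj}+P_{kk})+2\Av[R_{jj}R_{kk}+R_{jk}^2],\qquad\vartheta=2\iota\bar\rho+2\Av[r_0^2].$$
By Lemma \ref{der}, $\Theta_{jk}/\rho$ is flat and $\Theta_{jk}=\vartheta+O(\rho\sigma)$ for $j\ne k$. Note that $D\vartheta=0$.

\begin{lemma}\label{score}
For every edge, $n^{r/2}\nu^{-r}D^r\chi$ is flat and $\Phi_e^{(r)}\lesssim\rho^{r/2}$. For $r\ge2$ we have $D^r\xi\lesssim\rho^{(r+1)/2}\sigma$. If $e=\{j,k\}$ is not a loop, then
$$\xi=\sqrt\rho\,\hat Z_{jk}+O(\rho),\qquad\chi D\xi=-\chi\Theta_{jk}+O_2(\rho^{3/2}).$$
\end{lemma}

\begin{proof}
For $r\ge1$, $n^{r/2}\nu^{-r}D^r\Upsilon$ is $\ell^2$ times a sum of products of entries of powers $R(E_\pm)^{s_i}$, with $\sum_i(s_i-1)=2$. The first claim therefore follows from Lemma \ref{der}(i).

Since $\sum_{e'}V'_{e'}N_{e'}=\frac12\tr(\Psi N)$, for a non-loop we have
$$\xi=2\nu\sqrt n\,S_{jk}-\nu(Q\Psi Q)_{jk}+\Psi_{jk}=\sqrt\rho\,\hat Z_{jk}+O(\rho).$$
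For a loop the same computation gives $\xi=\frac12\sqrt\rho\,\hat Z_{jj}+O(\rho)$. In both cases $\xi\lesssim\sqrt\rho$. For $r\ge1$,
$$D^r\xi=(-1)^rr!\,n^{(1-r)/2}\Av\big[\tr(RN)^{r+1}\big]-\sum_{e'\ne e}V_{e'}^{(r+1)}(x_{e'})N_{e'}^{r+1}.$$
The first term is $O(\rho\,n^{(1-r)/2})$. Away from $e$, $N$ agrees with $-\nu(PE_e+E_eP-PE_eP)$. These entries are $O(\rho)$, and so is the sum of their squares. The second term is thus $O(\rho^r)$. This gives the bounds on $D^r\xi$ and $\Phi_e^{(r)}$.

For a non-loop, $\|PE_eP\|_{HS}\lesssim\rho$ implies
$$\sum_{e'\ne e}V''_{e'}N_{e'}^2=\sum_{i\notin e}\big(V''(x_{ji})P_{ki}^2+V''(x_{ki})P_{ji}^2\big)+O(\rho^{3/2}).$$
It remains to replace $V''$ by $\iota$. Let $t_i=V''(x_{ji})-\iota$. For distinct $i,i'\notin e$, the variables $t_i,t_{i'}$ are centered and independent. So $\E[t_it_{i'}\chi^2\hat P_{ki}^2\hat P_{ki'}^2]$ is controlled by the mixed derivative of $\chi^2\hat P_{ki}^2\hat P_{ki'}^2$ in $x_{ji}$ and $x_{ji'}$. Neither edge meets $k$, so this derivative is $O(1/n)$. Hence $\chi\sum_it_iP_{ki}^2=O_2(\rho n^{-1/2})$, and $n^{-1/2}\le\sqrt\rho$. The sum with $j$ and $k$ interchanged is the same.
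\end{proof}

\subsection{Proof of Theorem \ref{main}(i)}

\begin{prop}\label{key}
Let $\rho=n^{-2/p-\delta}$. Let $A(X)$ be skew-symmetric and smooth on $\{\Upsilon<\infty\}$, with bounded derivatives on $\{\Upsilon\le2\}$. Suppose that $\|A\|_{HS}\le1$, that $QAQ=0$, and that $DA=0$ for every edge. Then, uniformly in $A$,
$$\E\big[\chi\tr(\Psi[A,X])\big]\lesssim\sqrt{n\Delta}.$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}(i) from Proposition \ref{key}]
For $t>0$ let $\chi_t$ be the indicator that $\lambda_a\in J$ for all $a\in I$, multiplied by the product of $1-\theta((\lambda_a-\lambda_b)^2/t)$ over all pairs of eigenvalues in $J$. Apply Theorem \ref{abs} with the cutoff $\chi\chi_t$. If $A$ is as in that theorem, then $\chi_tA$ satisfies the hypotheses of the proposition. The spectrum is almost surely simple, so on letting $t\to0$ and using \eqref{chi}, we bound the distance by $\const/L+O(\sqrt\Delta)$. For small $\epsilon$ this is at most $n^{-\epsilon/2}$.
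\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Multiplying $A$ by $\prod_j\theta(4P_{jj})$ preserves the hypotheses and changes the expectation negligibly. We may therefore use Lemma \ref{transfer}.

\smallskip
\noindent\emph{Step 1: the commutator.} Let $C=[A,X]$. Then $\|C\|_{HS}\lesssim\sqrt n$ and $QCQ=0$. So $C$ has rank $O(n\rho)$, and for symmetric $F$,
\begin{equation}\label{C}
\sum_j|C_{jj}|\lesssim n\sqrt\rho,\qquad\tr(CF)\lesssim\sqrt n\,\|FP\|_{HS}.
\end{equation}
Write $C'_e=DC_e=[A,N]_e$, where $D$ belongs to the same edge $e$. Since $D^2C=0$,
\begin{equation}\label{leib}
\D^r(\chi C_e)=C_e\Phi_e^{(r)}+rC'_e\Phi_e^{(r-1)}.
\end{equation}
Let $d_j=(AP)_{jj}$. Then $\sum_jd_j=0$ and $|d|^2\le\sum_j|A\e_j|^2P_{jj}\lesssim\rho$. Direct computation gives $C'_{jj}=-2\nu d_jQ_{jj}$ and, for $j\ne k$,
$$C'_{jk}=\nu\big(-d_jQ_{kk}-d_kQ_{jj}+[A,Q]_{jk}Q_{jk}\big).$$
Hence $\|C'\|_{HS}\lesssim\sqrt{n\rho}$, and $C'_{jk}=-d_j-d_k$ up to a matrix of Hilbert--Schmidt norm $O(\sqrt n\,\rho^{3/2})$. With Lemma \ref{score} it follows that
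\begin{equation}\label{crude}
\sum_{e\text{ non-loop}}|\D^r(\chi C_e)|\lesssim n^{3/2}\rho^{r/2},\qquad\sum_{e\text{ loop}}|\D^r(\chi C_e)|\lesssim n\rho^{(r+1)/2}.
\end{equation}

\smallskip
\noindent\emph{Step 2: using the matching moments.} Put $\phi_e(x)=V'(x)-x$ for non-loops and $\phi_e(x)=V_0'(x)-x/2$ for loops. Since $\tr(XC)=0$,
\begin{equation}\label{phi}
\tfrac12\tr(\Psi C)=\sum_e\phi_e(x_e)C_e.
\end{equation}
We iterate Stein's identity, in the manner of \cite{barbour86}. Let $w_0=\phi_e$ and
$$w_{r+1}(x)=e^{V_e(x)}\int_x^\infty\big(w_r(y)-\E w_r(x_e)\big)e^{-V_e(y)}dy.$$
By regularity these functions have polynomial growth, and $\E[w_rg]=\E w_r\,\E g+\E[w_{r+1}g']$.

For a non-loop, $\E[\phi_ex_e^r]=r\E x_e^{r-1}-\E x_e^{r+1}=0$ for $r\le p-2$. Hence $\E w_r=0$ for these $r$, and Lemma \ref{transfer} gives
\begin{equation}\label{expand}
\E[\phi_ef]=\E[w_2\D^2f]=\E w_{p-1}\cdot\E[\D^{p-1}f]+\E[w_p\D^pf].
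\end{equation}
For a loop, the moment assumption gives in the same way $\E[\phi_ef]=\E[w_{q-1}\D^{q-1}f]$, with $q=\lceil p/2\rceil$.

Take $f=\chi C_e$. By \eqref{crude}, the loops contribute $O(n\rho^{p/4})=O(\sqrt{n\Delta})$, and the last term of \eqref{expand} contributes $O(\sqrt n\,\Delta)$. Regard $\Phi^{(r)}$ as a symmetric matrix with zero diagonal. By \eqref{leib} and the description of $C'$, it remains to prove that
\begin{equation}\label{goal}
\E\tr(C\Phi^{(p-1)})\lesssim\sqrt{n\Delta},\qquad\E\big[d^T\Phi^{(p-2)}\one\big]\lesssim\sqrt{n\Delta}.
\end{equation}

\smallskip
\noindent\emph{Step 3: the case $p=3$.} Write $\chi^{(r)}=\nu^{-r}D^r\chi$ and define, for $j\ne k$,
\begin{align*}
F^{(1)}_{jk}&=\chi^{(1)}+\chi\sqrt\rho\,\hat Z_{jk},\\
F^{(2)}_{jk}&=\chi^{(2)}+2\chi^{(1)}\sqrt\rho\,\hat Z_{jk}+\chi(\rho\hat Z_{jk}^2-\Theta_{jk}),
\end{align*}
with zero diagonals. Lemma \ref{score} gives $\Phi^{(r)}_{jk}=F^{(r)}_{jk}+O_2(\rho^{(r+1)/2})$.

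Take $j$ and $l$ as roots and let $k$ be a non-root. The function $\rho^{-r/2}F^{(r)}_{jk}$ is tame. It is multiplied by $(-1)^r$ under reflection of the $k$th coordinate, and is unchanged under reflection of any other non-root coordinate. Apply Lemma \ref{avg}, with blocks $B=(k)$, to $\rho^{-1/2}F^{(1)}_{jk}$ and to $\rho^{-1}F^{(2)}_{jk}\hat P_{kl}$. After restoring the terms $k=l$, this gives
$$(F^{(1)}\one)_j=O_2(\sqrt{n\rho}),\qquad(F^{(2)}P)_{jl}=O_2(\rho^{3/2}).$$
The diagonal entries of $F^{(2)}P$ are $O(\sqrt n\,\rho^{3/2})$. Therefore
$$\|\Phi^{(2)}P\|_{HS}=O_2(n\rho^{3/2}),\qquad|\Phi^{(1)}\one|=O_2(n^{3/2}\rho).$$
By \eqref{C} and $|d|\lesssim\sqrt\rho$, both quantities in \eqref{goal} are $O(\sqrt n\,\Delta)$.

\smallskip
\noindent\emph{Step 4: the case $p\ge4$.} Now a relative error $\sigma$ is affordable, because
\begin{equation}\label{afford}
n^{3/2}\rho^{(p-1)/2}\sigma=\sqrt n\,\Delta+n\rho^{(p-2)/2}\le2\sqrt{n\Delta}.
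\end{equation}
Expand $(D+\xi)^r\chi$. By Lemma \ref{score}, every term containing a derivative of $\chi$, or a derivative of $\xi$ of order at least two, is $O(\rho^{r/2}\sigma)$. So there are numerical constants $a_{r,i}$ such that
$$\Phi^{(r)}_{jk}=\chi\rho^{r/2}\sum_{0\le i\le r/2}a_{r,i}(\vartheta/\rho)^i\,\hat Z_{jk}^{\,r-2i}+O_2(\rho^{r/2}\sigma).$$
Extending the main term to the diagonal changes it by $O(\sqrt n\,\rho^{r/2})$ in Hilbert--Schmidt norm, which is within the error $n\rho^{r/2}\sigma$.

The second estimate in \eqref{goal} now follows from Lemma \ref{wick}, $d^T\one=0$ and \eqref{afford}. For the first, Lemma \ref{wick} and \eqref{C} give
$$\E\tr(C\Phi^{(p-1)})=\rho^{(p-1)/2}\,\E\big[\chi\beta\tr(C\hat Z)\big]+O(\sqrt{n\Delta}),$$
where $\beta$ is a fixed polynomial in $\vartheta/\rho$ and $\bar v$. Since $QCQ=0$,
$$\tr(C\hat Z)=\rho^{-1/2}(1-\bar\rho)^2\tr(\Psi C).$$
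The remaining term thus has the same form as the quantity we began with, but carries a small coefficient, and a crude bound will suffice.

We claim that $D^r\beta\lesssim\rho^{r/2}$ for $r\le2$. For $r=1,2$ we have $\|D^rK\|_{HS}\lesssim n^{-1/2}$. Also $|R\e_j|\lesssim\sqrt n$ by \eqref{cauchy}, so $\|D^rS\|_{HS}\lesssim\rho\,n^{1-r/2}$. Since $\rho\ge n^{-2/3}$, it follows that $\|D^rZ\|_{HS}\lesssim\sqrt{n\rho}\,\rho^{r/2}$. Hence $D^r\bar v\lesssim\rho^{r/2}$, and the claim follows from $D\vartheta=0$.

Consequently \eqref{crude} holds for $r\le2$ with $\chi\beta$ in place of $\chi$. In \eqref{phi}, use the first equality of \eqref{expand} at non-loops and no derivative at loops. This yields
$$\rho^{(p-2)/2}\,\E[\chi\beta\tr(\Psi C)]\lesssim\rho^{(p-2)/2}\big(n^{3/2}\rho+n\sqrt\rho\big)\lesssim\sqrt n\,\Delta,$$
which completes the proof of \eqref{goal}.
\end{proof}

\subsection{Proof of Theorem \ref{main}(ii)}

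Now $\Delta=n^{p\delta/2}\le n^{1/4}$. Since $\gamma$ is bounded away from zero, the number $|b|$ of Lemma \ref{der} is bounded above and below by positive constants. For disjoint blocks $B_1,B_2$ of size $p$, put
$$h(B_1,B_2)=\big(\zeta_{B_1}^T\hat P\,\zeta_{B_2}\big)^p,$$
and let $T=T(P)$ be the average of $h$ over all such pairs. The function $h$ is odd at both blocks. We will show that $T$ is close to
$$t_0=p^2\kappa_pb^p\rho^{p/2},$$
which has order $\Delta/n$, whereas under Haar measure $T$ has order at most $1/n$.

\smallskip
\noindent\emph{Haar measure.} Let $P$ be the projection onto a fixed set of at most $n\rho$ columns of a Haar matrix. The off-diagonal entries of $\hat P$ have bounded moments, because $|P\e_j|^2$ has a beta distribution and the off-diagonal part of $P\e_j$ has a uniform direction. Write $h=h(B_1,B_2)$ and $h'=h(B_3,B_4)$. If the two pairs share at most one index, some block is disjoint from the other three, and $\E h\overline{h'}=0$ by invariance. The remaining configurations form a fraction at most $\const/n^2$. Hence $\E|T|^2\le\const/n^2$, and
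\begin{equation}\label{haar}
\mathbb P(|T|\ge|t_0|/2)\le\const/\Delta^2.
\end{equation}

\smallskip
\noindent\emph{Wigner matrices.} Apply the expansion of Section \ref{sym} to $\chi h$ and to $\chi h\overline{h'}$, assuming first that all blocks are disjoint. These functions do not depend on $Y$, so every marked non-loop yields $p$ derivatives. Call an edge \emph{special} if it joins $B_1$ to $B_2$ or $B_3$ to $B_4$. Call a marked edge \emph{pendant} if it has an endpoint that lies in no block and on no other marked edge. Give a derivative the weight
$$\begin{cases}\sqrt\rho&\text{at a special edge},\\ n^{-1/2}&\text{at a loop or a pendant edge},\\(\rho/n)^{1/4}&\text{at any other edge}.\end{cases}$$

Each mixed derivative is $O$ of the product of its weights. To see this, use Lemma \ref{der}(ii). A walk between the endpoints of a special edge contains a simple path. That path is either the special edge itself, or it has at least two edges, none of which is a loop or pendant. In either case the weights absorb the factor $\sqrt{n\rho}$.

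A special edge therefore costs $\rho^{p/2}=\Delta/n$. A pendant edge costs $n\cdot n^{-p/2}\le n^{-1/2}$ after summing over its free endpoint. Every other marked edge costs at most $n^{-1}$, since $(\rho/n)^{p/4}\le\sqrt\Delta\,n^{-5/4}$. A group of $g\ge2$ edges with a common endpoint outside the blocks costs $n^{1-g}\le n^{-g/2}$ after summation. In summary, each non-special marked edge costs at most $n^{-1/2}$ for every block it meets.

At most one special edge is marked for each of the two pairs of blocks. So in $\E[\chi h\overline{h'}]$, the terms other than those with two special edges and no further marked edge total $O(\Delta n^{-2}+\Delta^2n^{-5/2})$.

Each of the $p^4$ remaining choices $(e,e')$ occurs exactly once. The $p$th moment of $x_e$ under $\mu_e-\mu_e^*$ is $\kappa_p$. Taylor's formula at $x_e=x_{e'}=0$ therefore gives the contribution
$$\Big(\frac{\kappa_p}{p!}\Big)^2\E^*\big[\partial_{x_e}^p\partial_{x_{e'}}^p(\chi h\overline{h'})\big]+O(\rho^{p+1/2}),$$
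where $\E^*$ refers to a hybrid. In the leading term of Leibniz's rule, each of the $2p$ factors receives one derivative at its own special edge. Every other term is smaller by a factor $\sqrt{n\rho}$. The nonzero coordinates of $\zeta_B$ are $p$th roots of unity, so Lemma \ref{der}(iii) gives
$$\partial_{x_e}^p\partial_{x_{e'}}^p(\chi h\overline{h'})=\chi\,(p!)^2b^{2p}\rho^p+O\big(\rho^p(n\rho)^{-1/2}\big).$$
Moreover $\E^*\chi=\E\chi+O(n^{-1/2})$. Indeed $\chi$ is flat, and the hybrid is reached by $O(n)$ replacements with two matching moments and boundedly many other changes.

Combining these estimates with \eqref{chi}, and treating $\E[\chi h]$ in the same way with one special edge, we obtain for small $\epsilon$
$$\big|\E[\chi h\overline{h'}]-t_0^2\big|\le\const\cdot t_0^2/L,\qquad\big|\E[\chi h]-t_0\big|\le\const\cdot|t_0|/L.$$

If the two pairs share exactly one index, two of the four blocks are disjoint from all the others. Expanding at these two blocks, with the same weights, gives $\E[\chi h\overline{h'}]\lesssim\Delta/n$. Such configurations form a fraction $O(1/n)$. Those with larger overlap form a fraction $O(n^{-2})$, and for them $\E[\chi h\overline{h'}]\lesssim1$. Altogether,
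$$\E\big[\chi|T-t_0|^2\big]\le\const\cdot t_0^2/L.$$
By \eqref{chi}, it follows that $|T|\ge|t_0|/2$ with probability at least $1-\const/L$.

\smallskip
\noindent\emph{The test.} Recall that, with overwhelming probability, $P$ is the projection onto one of at most $L^2$ deterministic sets of columns of $U_I$. Let $\mathcal E$ be the set of $n\times m$ matrices for which at least one of these projections satisfies $|T|\ge|t_0|/2$. By the preceding estimate and \eqref{haar},
$$\mathbb P(U_I\in\mathcal E)\ge1-\const/L,\qquad\mathbb P(M_m\in\mathcal E)\le\const\cdot L^2/\Delta^2.$$
For small $\epsilon$ and large $n$, the difference is at least $1-n^{-\epsilon/2}$. \qed

\end{document}
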